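\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathrm{MCG}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\mf}{\mathfrak}

\title{On the arithmeticity of Jones representations at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the image of the braid group $B_n$ in the Temperley--Lieb algebra at a root of unity of order $\ell\ne 1,2,3,4,6$. We show that the image is arithmetic in every simple module whose label lies outside the Weyl alcove, for every $n$. This extends Venkataramana's theorem on the Burau representation. For $n\ge 2\ell-1$ we determine the image in the whole algebra, up to finite index, in terms of its image in the $SU(2)$-TQFT. We also deduce an arithmeticity theorem for mapping class groups of surfaces of any genus with enough marked points.
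\end{abstract}

\section{Introduction}

Fix a root of unity $t$ of order $\ell$. The Jones representation \cite{Jones} maps the braid group $B_n$ to the Temperley--Lieb algebra $A_n$ with parameter $t$. The simple modules $D_{n,\lambda}$ of this algebra are labeled by the integers $0\le\lambda\le n$ with $\lambda\equiv n \bmod 2$. One can think of $D_{n,\lambda}$ as the space attached to a disc with $n$ marked points colored $1$ and boundary colored $\lambda$. We call the label
\[
\text{\emph{inner} if }\ \lambda\le \ell-2,\qquad \text{\emph{outer} if }\ \ell-1\le\lambda\le n-2 .
\]
The module $D_{n,n}$ is trivial. The inner labels fill the Weyl alcove, and their modules are the $SU(2)$-TQFT representations. For fixed $\ell$ they account for an exponentially small fraction of the dimension of $A_n$. Every $D_{n,\lambda}$ has an invariant Hermitian form over $\Q(t)$ and an invariant $\Z[t]$-lattice. So the image of $B_n$ lies in the arithmetic group $U_{n,\lambda}$ of unitary automorphisms of that lattice.

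The image of a quantum representation is usually approached in stages: one asks whether it is irreducible, whether it is infinite, and what its closure is. A last question remains once the closure is known. The image may have finite index in the ambient arithmetic group, in which case it is called \emph{arithmetic}, or it may have infinite index. This paper is about that question.

Much is known about the earlier stages. Irreducibility at prime level was proved by Roberts \cite{Rob} for closed surfaces and by Kuperberg and Ming \cite{KM} for arbitrary boundary colors; see also \cite{KS}. Infiniteness was studied by Jones \cite{Jones86} and Funar \cite{Fun}, and recently for general braided categories in \cite{LR,ABCPT}. Density was proved by Freedman, Larsen and Wang \cite{FLW} for the inner modules. Kuperberg \cite{Ku} proved Zariski density when $t$ is not a root of unity, and \cite{KM} extends this to all colors for transcendental $t$. For the $SO(3)$ theory at prime level, Detcherry, Godfard and Santharoubane \cite{DGS} extended the density theorem of Larsen and Wang \cite{LW} to all colorings in genus at least $3$, and proved surjectivity modulo unramified primes. Neither density nor surjectivity modulo primes decides whether the index is finite.

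Results on arithmeticity are concentrated on the Burau representation, which is the case $\lambda=n-2$. A'Campo \cite{AC} treated $t=-1$. Deligne and Mostow \cite{DM} and McMullen \cite{McM} found both arithmetic and non-arithmetic images for small $n$. Venkataramana \cite{Ven14} proved that the image is arithmetic whenever $n>2\ell$, and Menet and Nguyen \cite{MN} obtained further cases with fewer strands. Deroin and Eynard \cite{DE} identified a few Fibonacci representations of small dimension with lattices. As far as we know, arithmeticity was not known for any outer label $\lambda<n-2$. We prove it for all of them.

Throughout the paper $\ell\notin\{1,2,3,4,6\}$. These $t$ are the non-lattice roots of unity of \cite{Ku}.

\begin{theorem}\label{main}
For every $n$ and every outer label $\lambda$, the image of $B_n$ has finite index in $U_{n,\lambda}$. Moreover, the braids that act trivially on all inner modules map onto a subgroup of finite index in $\prod_{\lambda\ \mathrm{outer}}U_{n,\lambda}$.
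\end{theorem}

The first case beyond the Burau representation is $\ell=5$, $n=8$, $\lambda=4$, in dimension $20$. For fixed $\lambda$ the dimension grows exponentially with $n$.

The algebra $A_n$ is not semisimple, and the next theorem includes its radical. Let $\Lambda_n\subset A_n$ be the $\Z[t]$-span of the braids, and let $U_n$ be the group of unitary elements of $\Lambda_n$.

\begin{theorem}\label{whole}
Let $n\ge 2\ell-1$. The image of $B_n$ in $A_n$ contains a subgroup of finite index in the kernel of $U_n\to\prod_{\lambda\ \mathrm{inner}}U_{n,\lambda}$.
\end{theorem}

Thus, up to finite index, the image of the Jones representation is the full preimage of the image of the TQFT representation. Our method says nothing about the latter. The inner modules are positive definite when $t=e^{2\pi i/\ell}$, so their images contain no nontrivial unipotent elements. Some restriction on $\lambda$ is necessary in Theorem \ref{main}, because $B_3$ has image of infinite index in $U_{3,1}$ for large $\ell$ \cite{McM}.

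Now let $\Sigma$ be a compact connected oriented surface, possibly with boundary, with $n$ marked points. A disc around the marked points gives half twists $\sigma_1,\dots,\sigma_{n-1}$ in the mapping class group $\M(\Sigma,n)$. Let $V$ be a finite-dimensional representation of a central extension of $\M(\Sigma,n)$ over a number field containing $t$, with the kernel of the extension acting by scalars. We say that $V$ is \emph{of Jones type} if it has an invariant lattice and the half twists have lifts that make $V$ an $A_n$-module.

\begin{theorem}\label{surf}
Let $n\ge 2\ell+2$. Let $V$ be an irreducible representation of Jones type whose restriction to $B_n$ has a composition factor with an outer label. Then the image of the normal subgroup generated by the lifted half twists is arithmetic in its Zariski closure over $\Q$. If this subgroup acts absolutely irreducibly, then the projective image of $\M(\Sigma,n)$ is arithmetic as well.
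\end{theorem}

In genus zero, representations of Jones type with arbitrary colors $c_j\le\ell-1$ on the further boundary components are obtained from the $D_{N,\lambda}$ by cabling and inserting Jones--Wenzl projectors. In higher genus the Temperley--Lieb relations hold in the non-semisimple $\mf{sl}(2)$ theories when the marked points are colored $1$. There the invariant lattice is a hypothesis that we do not verify.

The difficulty in Theorem \ref{main} is that a braid on few strands acts on a large module as an operator tensored with a large identity matrix. This is very far from the transvections that drive the Burau case. We get around it by proving the two assertions together. The second assertion for $n$ strands supplies braids that act on a single simple module, and these give transvections on $n+1$ strands. The induction can start because $A_{\ell+1}$ has only one outer module, and a power of a Dehn twist acts trivially on all the other simple modules. Adding one strand at a time while separating the simple modules is the plan of the density proofs in \cite{FLW,Ku,KM}. Here Margulis's theorems take the place of Goursat's lemma for Lie groups.

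Section 2 collects the background. Section 3 gives a criterion for arithmeticity. Sections 4 and 5 contain the base case and the induction, and Section 6 proves Theorems \ref{main} and \ref{whole}. Section 7 develops tools for amalgamating arithmetic subgroups, which we use in Section 8 to prove Theorem \ref{surf}.

\section{Background}

\subsection{The modules $D_{n,\lambda}$}

Put $K=\Q(t)$ and $k=\Q(t+t^{-1})$. Our assumption on $\ell$ says that $k\neq\Q$. The $K$-algebra $A_n$ is generated by idempotents $p_1,\dots,p_{n-1}$ with
\[
p_ip_{i\pm1}p_i=\frac{t}{(1+t)^2}\,p_i,\qquad p_ip_j=p_jp_i\quad(|i-j|\ge2).
\]
The Jones representation is $\sigma_i\mapsto 1-(1+t)p_i$. So $\sigma_i$ has eigenvalues in $\{1,-t\}$, and the braids span $A_n$. They are unitary for the conjugate-linear anti-involution $*$ that fixes each $p_i$. The ring $\Lambda_n$ is a quotient of the Hecke algebra over $\Z[t]$, so it is a lattice in $A_n$.

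Let $W_{n,\lambda}$ be the standard module with $\lambda$ through strands, that is, the Specht module with rows $(n\pm\lambda)/2$. Its head $D_{n,\lambda}$ is absolutely simple and carries a nondegenerate invariant Hermitian form. We put $W_{n,\lambda}=D_{n,\lambda}=0$ if $\lambda<0$ or $\lambda>n$. The module $W_{n,n-2}$ is the reduced Burau representation, on which the full twist $\Delta_n^2$ acts by $t^n$. For $n\ge3$, the defining relations show that $D_{n,n}$ is the only module of dimension one.

A label $\lambda$ is \emph{critical} if $\ell$ divides $\lambda+1$. Otherwise, let $\lambda^+$ be its reflection in the next critical value above it, and, if $\lambda\ge\ell$, let $\lambda^-$ be its reflection in the next one below it. We use the following facts \cite{GW,RSA}.

\begin{enumerate}
\item[(T1)] There is an exact sequence of $A_n$-modules $0\to W_{n,\lambda-1}\to W_{n+1,\lambda}\to W_{n,\lambda+1}\to0$.
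\item[(T2)] If $\lambda$ is critical, then $W_{n,\lambda}=D_{n,\lambda}$ is projective. Otherwise there is an exact sequence $0\to D_{n,\lambda^+}\to W_{n,\lambda}\to D_{n,\lambda}\to 0$, which does not split when $\lambda^+\le n$.
\item[(T3)] For inner $\lambda$, the projective cover of $D_{n,\lambda}$ is $W_{n,\lambda}$. For non-critical $\lambda\ge\ell$, it contains $W_{n,\lambda^-}$, and its radical layers are $D_{n,\lambda}$, then $D_{n,\lambda^-}\oplus D_{n,\lambda^+}$, then $D_{n,\lambda}$.
\end{enumerate}

\begin{lemma}\label{branch}
Consider $P=D_{n+1,\lambda}$ as an $A_n$-module.
\begin{enumerate}
\item[a)] If $\lambda$ is not critical, then $P$ is the orthogonal sum $D_{n,\lambda-1}\oplus D_{n,\lambda+1}$, where the second summand is omitted if $\lambda+1$ is critical.
\item[b)] If $\lambda\le n-1$ is critical, then the socle $E\cong D_{n,\lambda+1}$ of $W_{n,\lambda-1}\subset P$ is totally isotropic, and $W_{n,\lambda-1}\subset E^\perp$. The quotient $E^\perp/E$ is the orthogonal sum of $M_1=W_{n,\lambda-1}/E\cong D_{n,\lambda-1}$ and $M_2\cong D_{n,(\lambda+1)^+}$.
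\end{enumerate}
In particular, the composition factors of $P$ have labels at least $\lambda-1$, and an inner module restricts to a direct sum of inner modules.
\end{lemma}

\begin{proof}
In a module with a nondegenerate invariant form, a simple submodule $E$ is either nondegenerate or totally isotropic. In the second case it occurs again, as the quotient by $E^\perp$. So such a module without repeated composition factors is an orthogonal sum of simple modules.

The summands listed in a) for $\lambda$ and for $\lambda^+$ together make up the composition factors of $W_{n,\lambda-1}\oplus W_{n,\lambda+1}$. This is read off from (T2) in each of the three cases $\lambda\equiv0$, $\lambda\equiv-2$ and $\lambda\not\equiv 0,-2$ modulo $\ell$. Hence a) follows from (T1) by downward induction on $\lambda$.

In b), $E$ is not a direct summand, so it is totally isotropic. The module $W_{n,\lambda-1}$ has no quotient isomorphic to $E$, so it lies in $E^\perp$. By (T1) and (T2), the composition factors of $E^\perp/E$ are the two listed, and they are distinct.
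\end{proof}

\subsection{Arithmetic groups}

Let $\Gamma$ be a group of automorphisms of a finite-dimensional $\Q$-vector space, preserving a lattice. We call a nilpotent endomorphism $x$ \emph{good} if $\exp(mx)\in\Gamma$ for some integer $m\ge1$. We call a connected $\Q$-group $H$ \emph{full} if $\Gamma\cap H$ is an arithmetic subgroup of $H$. Every nilpotent element in the Lie algebra of a full group is good. We use three known results.

\begin{enumerate}
\item[(A1)] (Malcev; see \cite[Ch.~II]{RagB}.) Let $\mf n$ be a Lie algebra of nilpotent endomorphisms over $\Q$. For a subgroup $\Gamma'\subset\Gamma\cap\exp\mf n$, the $\Q$-span of $\log\Gamma'$ is a Lie subalgebra consisting of good elements. In particular the good elements of $\mf n$ form a subalgebra. If this is all of $\mf n$, then $\exp\mf n$ is full.
\item[(A2)] (Vaserstein \cite{Vas}, Raghunathan \cite{Rag}, Venkataramana \cite{Ven94}; see also \cite{BM}.) Let $H$ be almost $\Q$-simple, of real rank at least $2$. If the unipotent radicals of two opposite proper parabolic $\Q$-subgroups are full, then $H$ is full.
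\item[(A3)] (Margulis \cite[Ch.~IX]{Mar}.) Let $\Lambda$ be an irreducible lattice in a semisimple real algebraic group of real rank at least $2$. Every normal subgroup of $\Lambda$ is finite or of finite index, and every finite-dimensional representation of $\Lambda$ in characteristic zero is semisimple.
\end{enumerate}

Let $V$ be a Hermitian space over $K$ of dimension at least $3$ that contains a nonzero isotropic vector. Let $\Lambda$ be an arithmetic subgroup of $U(V)$. The determinants of its elements are roots of unity, by Kronecker's theorem. So $\Lambda\cap SU(V)$ has finite index in $\Lambda$. It is an irreducible lattice in a product of $[k:\Q]\ge2$ noncompact groups, so the conclusions of (A3) hold for $\Lambda$. By Borel's density theorem, it is Zariski dense in the $\Q$-group $SU(V)$. The representation $V\otimes_\Q\C$ of this group is a sum of $[K:\Q]$ pairwise non-isomorphic irreducibles. Burnside's theorem therefore gives
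\begin{equation}\label{span}
\Q\text{-span of }\Lambda=\End_K(V).
\end{equation}

\subsection{Notations and conventions}

Hermitian forms are nondegenerate and linear in the first variable. Groups defined over $k$ are regarded as $\Q$-groups unless we say otherwise. For vectors $a,b$, we write $ab^*$ for the operator $y\mapsto\langle y,b\rangle a$, and we put
\[
x(a,b)=ab^*-ba^*.
\]
For a totally isotropic subspace $E$, let $\mf n_E$ be the $\Q$-span of the $x(e,y)$ with $e\in E$ and $y\in E^\perp$. Then $\exp\mf n_E$ is the group of unitary maps that are trivial on $E$ and on $E^\perp/E$. For $e,f\in E$ and $y,z\in E^\perp$ we have
\begin{equation}\label{bracket}
[x(e,y),x(f,z)]=\langle y,z\rangle fe^*-\langle z,y\rangle ef^*.
\end{equation}

Let $\Theta_{n,\lambda}\subset B_n$ be the group of braids that act trivially on every simple $A_n$-module other than $D_{n,\lambda}$. Let $R_n\subset B_n$ be the group of braids that act trivially on all simple $A_n$-modules. We will prove the following statement by induction.

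\begin{enumerate}
\item[$(S_n)$] For every outer $\lambda$, the space $D_{n,\lambda}$ has dimension at least $3$ and contains a nonzero isotropic vector, and the image of $\Theta_{n,\lambda}$ has finite index in $U_{n,\lambda}$.
\end{enumerate}
For $n\le\ell$ there are no outer labels.

\section{A criterion for arithmeticity}

In this section $V$ is a Hermitian space over $K$. The group $\Gamma\subset U(V)$ preserves a lattice, acts absolutely irreducibly, and is generated by elements with eigenvalues in $\{1,-t\}$. The image of $B_n$ in any $U(D_{n,\lambda})$ is such a group. The use of units in the next proof follows Sharma and Venkataramana \cite{SV}.

\begin{lemma}\label{crit}
Suppose there are orthogonal vectors $v,w$, with $v\ne0$ isotropic and $w$ not isotropic, such that $x(av,w)$ is good for all $a\in K$. Then $\Gamma$ is an arithmetic subgroup of $U(V)$.
\end{lemma}

\begin{proof}
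Let $N_v=\exp\mf n_{Kv}$. The map $\exp x(v,y)\mapsto y$ is a homomorphism from $N_v$ onto $v^\perp/Kv$. Its kernel is the transvection group $T_v=\{1+cvv^*:\bar c=-c\}$. By \eqref{bracket},
\[
[x(av,w),x(v,w)]=\langle w,w\rangle(\bar a-a)vv^*.
\]
So $T_v$ is full, by (A1).

\emph{Step 1: the Zariski closure.} Let $\mf g$ be the Lie algebra of the Zariski closure of $\Gamma$ in $GL(V_\C)$, where $V_\C=V\otimes_K\C$. The determinant has finite image on $\Gamma$, so $\mf g\subset\mf{sl}(V_\C)$. The algebra $\mf g$ contains $vv^*$. It also contains $avw^*-\bar awv^*$ for $a=1$ and $a=t$, so it contains $vw^*$.

By Clifford's theorem, $V_\C$ is a semisimple $\mf g$-module and $\Gamma$ permutes its isotypic components transitively. If a generator moved a component in a cycle of length $c>1$, its spectrum would contain a coset of the $c$-th roots of unity. The set $\{1,-t\}$ contains no such coset, so there is only one component. Since $\mf g$ contains an element of rank one, $V_\C$ is irreducible under $\mf g$.

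An irreducible subalgebra of $\mf{sl}(V_\C)$ that is normalized by a transvection is $\mf{sl}(V_\C)$ or a symplectic algebra \cite[Theorem 1.4]{Katz}. In a symplectic algebra, two elements of rank one with the same image are proportional. Since $vv^*$ and $vw^*$ are not proportional, $\mf g=\mf{sl}(V_\C)$. Equivalently, $\Gamma\cap SU(V)$ is Zariski dense in the $k$-group $SU(V)$.

\emph{Step 2: the group $N_v$ is full.} Let $v'\in\Gamma v$ with $\langle v,v'\rangle\ne0$. The special unitary group of the plane $Kv+Kv'$ is $SL_2(k)$, and its unipotent subgroups $T_v$ and $T_{v'}$ are full. Since $k\ne\Q$, this $SL_2$ is full by (A2). So for all $u$ in a subgroup of finite index in the units of $k$, the group $\Gamma$ contains the map
\[
\theta_{v'}(u):\quad v\mapsto uv,\qquad v'\mapsto u^{-1}v',\qquad \text{identity on }(Kv+Kv')^\perp .
\]
Let $Y\subset v^\perp/Kv$ be the $\Q$-span of the image of $\Gamma\cap N_v$. Conjugation by $\theta_{v'}(u)$ acts on $v^\perp/Kv$ as multiplication by $u$. These units generate $k$, because a proper subfield of a totally real field has smaller unit rank. Hence $Y$ is a $k$-subspace.

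Fix one such $v'$. The group $N_v$ acts simply transitively on the isotropic lines that are not orthogonal to $v$. So for $g\in SU(V)$ with $\langle gv',v\rangle\ne0$, there is a unique $h_g\in N_v$ with $Kgv'=Kh_gv'$. Let $y(g)$ be its image in $v^\perp/Kv$. If $g\in\Gamma$, we can choose $u\ne1$ such that $\Gamma$ contains both $\theta=\theta_{v'}(u)$ and $\theta_{gv'}(u)=h_g\theta h_g^{-1}$. Then $h_g\theta h_g^{-1}\theta^{-1}$ lies in $\Gamma\cap N_v$ and has image $(1-u)y(g)$. Thus $y(g)\in Y$.

The map $y$ is a morphism of $k$-varieties from an open subset of $SU(V)$ onto $v^\perp/Kv$. By Step 1, its values on $\Gamma\cap SU(V)$ lie in no proper $k$-subspace. So $Y=v^\perp/Kv$, and $N_v$ is full.

The conjugate $N_{v'}$ is then full too. These are the unipotent radicals of opposite parabolic subgroups, and (A2) finishes the proof.
\end{proof}

\begin{corollary}\label{heis}
Let $E\ne0$ be a totally isotropic subspace of $V$, and put $M=E^\perp/E$. Let $\Gamma'\subset\Gamma$ be a subgroup that acts trivially on $E$ and on $M$. Let $X\subset\Hom_K(M,E)$ be the $\Q$-span of the maps $(g-1)|_{E^\perp}$ with $g\in\Gamma'$. Suppose that for some non-isotropic $w\in E^\perp$ we have $ew^*\in X$ for all $e\in E$. Then $\Gamma$ is arithmetic.
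\end{corollary}

\begin{proof}
Let $\mf s\subset\mf n_E$ be the span of $\log\Gamma'$. Restriction to $E^\perp$ maps $\mf s$ onto $X$ and $x(e,w)$ to $ew^*$. Its kernel on $\mf n_E$ is the central subspace $\mf z$ spanned by the $x(f,e)$ with $e,f\in E$. So $x(e,w)\in\mf s+\mf z$ for all $e\in E$. By \eqref{bracket}, $[x(e,w),x(f,w)]=\langle w,w\rangle x(f,e)$, and therefore $\mf z\subset\mf s$. Hence every $x(e,w)$ is good, and Lemma \ref{crit} applies.
\end{proof}

\section{The base case}

For $n=\ell+1$ the only outer module is the Burau representation $P=D_{\ell+1,\ell-1}$, of dimension $\ell$. The commutator in the first half of the next proof is due to Venkataramana \cite{Ven14}; compare also \cite{MN}.

\begin{lemma}\label{base}
The statement $(S_{\ell+1})$ holds.
\end{lemma}

\begin{proof}
Apply Lemma \ref{branch}(b) to $P$. Here $E$ is an isotropic line on which $B_\ell$ acts trivially, $M=E^\perp/E$ is $D_{\ell,\ell-2}$, and $E^\perp=W_{\ell,\ell-2}$. By Lemma \ref{branch}(a), $M$ restricts to the Burau representation of $B_{\ell-1}$. So $g=\Delta_{\ell-1}^2$ acts on $M$ by $t^{-1}$ and on $E$ by $1$.

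The $t^{-1}$-eigenspace of $g$ in $E^\perp$ is a complement to $E$. It is not $B_\ell$-invariant, by (T2). So for some $\beta\in B_\ell$ the commutator $[\beta,g]$ is nontrivial on $E^\perp$, although it is trivial on $E$ and on $M$. Let $\Gamma'$ be the image of the group of all braids in $B_\ell$ that are trivial on $E$ and $M$, and let $X$ be as in Corollary \ref{heis}. Then $X$ is nonzero and $B_\ell$-invariant. It is a $K$-subspace, because conjugation by $g$ multiplies it by $t$. Since $M$ is simple, $X=\Hom_K(M,E)$. By Corollary \ref{heis}, the image of $B_{\ell+1}$ has finite index in $U_{\ell+1,\ell-1}$.

Next consider the twist $\Delta_\ell^2$. It acts trivially on $E$ and by $t^\ell=1$ on $M$, so it is unipotent on $P$. Suppose that it were trivial on $P$. The identity
\[
\Delta_{\ell+1}^2\Delta_\ell^{-2}=\sigma_\ell\,\Delta_\ell^2\Delta_{\ell-1}^{-2}\,\sigma_\ell
\]
would then give $g=t^{-1}\sigma_\ell^2$ on $P$. The eigenvalues of the right side lie in $\{t,t^{-1}\}$, but $g$ fixes $E$. So $\Delta_\ell^2$ has infinite order on $P$.

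Every other simple $A_{\ell+1}$-module has a non-critical label, so it is semisimple over $A_\ell$. On each simple summand the central element $\Delta_\ell^2$ acts by a scalar, and taking determinants shows that this scalar is a root of unity. Hence some power of $\Delta_\ell^2$ lies in $\Theta_{\ell+1,\ell-1}$. The image of this normal subgroup is therefore infinite, and it has finite index by (A3).
\end{proof}

\section{The induction}

In this section we assume $(S_n)$ for some $n\ge\ell+1$. The first lemma says that the braid group reaches the radical of $A_n$. For non-critical $\lambda$ with $\lambda^+\le n$, put
\[
X_\lambda=\Hom_K(D_{n,\lambda},D_{n,\lambda^+}).
\]
For $\beta\in R_n$, the action of $\beta-1$ on $W_{n,\lambda}$ is an element $c_\lambda(\beta)$ of $X_\lambda$. The map $c_\lambda$ is a homomorphism, equivariant for conjugation by $B_n$.

\begin{lemma}\label{ext}
Suppose that at least one of $\lambda,\lambda^+$ is outer. Then $X_\lambda$ is a simple $\Q[B_n]$-module, and $c_\lambda(R_n)$ spans it over $\Q$.
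\end{lemma}

\begin{proof}
Let $\nu\in\{\lambda,\lambda^+\}$ be outer, and put $\Theta=\Theta_{n,\nu}$. By \eqref{span}, a $\Theta$-invariant $\Q$-subspace of $X_\lambda$ is closed under composition with $\End_K(D_{n,\nu})$. So it consists of all maps that vanish on a fixed $K$-subspace if $\nu=\lambda^+$, and of all maps into a fixed $K$-subspace if $\nu=\lambda$. If it is $B_n$-invariant, so is that $K$-subspace. This proves that $X_\lambda$ is simple.

Suppose that $c_\lambda=0$. Then $\Theta$ acts on $W_{n,\lambda}$ through $\Theta/R_n$, which has finite index in $U_{n,\nu}$. By (A3) this action is semisimple. The group $\Theta$ is trivial on one composition factor, and irreducible and nontrivial on the other. So $W_{n,\lambda}$ is the sum of two $\Theta$-isotypic components. Both are $B_n$-invariant, since $\Theta$ is normal. This contradicts (T2).
\end{proof}

\begin{lemma}\label{each}
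Let $\lambda$ be an outer label for $n+1$. Then $P=D_{n+1,\lambda}$ has dimension at least $3$ and contains a nonzero isotropic vector, and the image of $B_{n+1}$ has finite index in $U_{n+1,\lambda}$.
\end{lemma}

\begin{proof}
In each case we find the vectors $v,w$ of Lemma \ref{crit}. Their existence also gives the first two assertions.

\emph{Case 1: $\lambda$ is not critical.} Then $\lambda\ge\ell$, and $\lambda-1$ is outer for $n$. By Lemma \ref{branch}(a), $\Theta_{n,\lambda-1}$ acts as an arithmetic group on the summand $D_{n,\lambda-1}$ of $P$, and trivially on its orthogonal complement. By $(S_n)$, this summand contains orthogonal vectors $v,w$ with $v\neq 0$ isotropic and $w$ not isotropic. All $x(av,w)$ are good, so Lemma \ref{crit} applies.

\emph{Case 2: $\lambda$ is critical.} Use the notation of Lemma \ref{branch}(b), with $M=M_1\oplus M_2$. The group $R_n$ acts trivially on $E$ and on $M$. Let $X\subset\Hom_K(M,E)$ be the span that Corollary \ref{heis} attaches to its image.

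We have $(\lambda-1)^+=\lambda+1$. If $\lambda\ge\ell$, then $\lambda-1$ is outer for $n$. If $\lambda=\ell-1$, then $n\equiv\ell \bmod 2$, so $n\ge\ell+2$ and $\lambda+1$ is outer for $n$. In either case Lemma \ref{ext} shows that $X$ restricts onto $\Hom_K(M_1,E)$.

We claim that $X$ contains all maps that vanish on $M_2$. This is clear if $M_2=0$. Otherwise $\lambda+1$ is outer for $n$, and $\Theta_{n,\lambda+1}$ acts trivially on $M$. By \eqref{span}, $X$ is then a left $\End_K(E)$-module. So $X=\Hom_K(M/M_0,E)$ for a subspace $M_0$, which is $B_n$-invariant and does not contain $M_1$. Hence $M_0\subset M_2$, which proves the claim. Now apply Corollary \ref{heis} to a lift $w$ of a non-isotropic vector of $M_1$.
\end{proof}

It remains to separate the modules from one another.

\begin{lemma}\label{sep}
Let $\lambda$ be an outer label for $n+1$, and let $\mu$ be a label for $n+1$ that is inner or greater than $\lambda$. Then the kernel of $B_{n+1}$ on $D_{n+1,\mu}$ has infinite image in $U_{n+1,\lambda}$.
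\end{lemma}

\begin{proof}
Put $\nu=\lambda-1$ if $\lambda\ge\ell$, and $\nu=\ell$ if $\lambda=\ell-1$. As in the last proof, $\nu$ is outer for $n$, and $D_{n,\nu}$ is a composition factor of $D_{n+1,\lambda}$.

Suppose first that $D_{n,\nu}$ is not a composition factor of $D_{n+1,\mu}$. Then $\Theta_{n,\nu}$ acts unipotently on $D_{n+1,\mu}$, so some term of its derived series acts trivially there. Every term of the derived series has infinite image on $D_{n,\nu}$, by Zariski density. This proves the lemma in that case.

By Lemma \ref{branch}, the only other case is $\lambda=\ell-1$ and $\mu=\ell+1$. Here $\mu$ is not critical, so $R_n$ acts trivially on $D_{n+1,\mu}$. By Lemma \ref{ext}, it acts on $W_{n,\ell-2}\subset D_{n+1,\lambda}$ as a nontrivial unipotent group, which is infinite.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{whole}}

\begin{proof}[Proof of Theorem \ref{main}]
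It is enough to prove $(S_n)$ for all $n$. By Lemma \ref{base}, we may assume $(S_n)$ for some $n\ge\ell+1$ and deduce $(S_{n+1})$.

Fix an outer label $\lambda$ for $n+1$. By Lemma \ref{each} and (A3), each kernel in Lemma \ref{sep} has image of finite index in $U_{n+1,\lambda}$. If two normal subgroups of $B_{n+1}$ have this property, so does their intersection. Indeed, it contains their commutator subgroup, whose image is infinite, and (A3) applies again. So the braids that are trivial on all inner modules, and on all $D_{n+1,\mu}$ with $\mu>\lambda$, have image of finite index in $U_{n+1,\lambda}$.

Now let $\Gamma\subset\prod_{\lambda\ \mathrm{outer}}U_{n+1,\lambda}$ be the image of the braids that are trivial on all inner modules. Filter the product by the subproducts over $\lambda\le\lambda_0$. We have just shown that $\Gamma$ has finite index in each successive quotient. So $\Gamma$ has finite index in the product, and it meets each factor in a subgroup of finite index. Together with Lemma \ref{each}, this is $(S_{n+1})$.
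\end{proof}

\begin{proof}[Proof of Theorem \ref{whole}]
Let $J$ be the radical of $A_n$, and put $\mf r=\{x\in J:x^*=-x\}$. The unitary elements of $1+J$ form the unipotent group $\exp\mf r$. The unitary automorphisms of a lattice in the line $D_{n,n}$ form a finite group. So by Theorem \ref{main}, it is enough to show that $\exp\mf r$ is full for the image of $B_n$. Let $\mf s\subset\mf r$ be the Lie algebra spanned by the logarithms of the images of elements of $R_n$. We show that $\mf s=\mf r$.

By (T3), the bimodule $J/J^2$ is the sum of the $X_\lambda$ and of the spaces $\Hom_K(D_{n,\lambda^+},D_{n,\lambda})$, over all non-critical $\lambda$ with $\lambda^+\le n$. The involution exchanges the two families. So the action on the standard modules gives an isomorphism
\begin{equation}\label{layer}
\mf r/(\mf r\cap J^2)\cong\bigoplus_\lambda X_\lambda .
\end{equation}
At least one of $\lambda,\lambda^+$ is outer in each summand. Indeed, if $\lambda\ge\ell$ then $\lambda$ is outer, and if $\lambda$ is inner then $\ell\le\lambda^+\le2\ell-2<n$.

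The simple $\Q[B_n]$-modules $X_\lambda$ are pairwise non-isomorphic. To see this, note that the outer labels among $\lambda,\lambda^+$ are exactly the outer $\nu$ for which $\Theta_{n,\nu}$ acts nontrivially on $X_\lambda$. Two summands have the same set of outer labels only if they are $X_{\nu^-}$ and $X_\nu$, with $\nu^-$ inner and $\nu^+=n$. These have different dimensions, because $\dim D_{n,\nu^-}>1$. By Lemma \ref{ext}, $\mf s$ therefore maps onto \eqref{layer}.

It remains to check that $\mf r\cap J^2=[\mf r,\mf r]$. Since $J=\mf r\otimes_kK$, this amounts to $J^2=[J,J]$. Lift the primitive central idempotents of $A_n/J$ to orthogonal idempotents $\varepsilon_\nu$. By (T3), $J^2$ is the sum of the spaces $\varepsilon_\nu J^2\varepsilon_\nu$, and these vanish for inner and for critical $\nu$. For the other $\nu$, the space is spanned by the products $xy$ with $x\in\varepsilon_\nu J\varepsilon_{\nu^-}$ and $y\in\varepsilon_{\nu^-}J\varepsilon_\nu$, because $W_{n,\nu^-}$ does not split. Now $xy=[x,y]+yx$ with $yx\in\varepsilon_{\nu^-}J^2\varepsilon_{\nu^-}$, so the claim follows by induction on $\nu$.

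A subalgebra of a nilpotent Lie algebra that maps onto its abelianization is the whole algebra. So $\mf s=\mf r$, and (A1) finishes the proof.
\end{proof}

\section{Tools for amalgamating arithmetic groups}

On a general surface we have no branching rule to produce transvections. We use instead a lemma that needs no knowledge of the representation. Its proof relies on the rank two commutator argument of Tits \cite{Tits}, in the spirit of the strong gradings of \cite{EJK}. We say that a subgroup $L$ \emph{normally generates} a connected group $H$ if the ideal generated by $\mf l$ in $\mf h$ is all of $\mf h$.

\begin{lemma}\label{amalg}
Let $\Gamma\subset GL(V)$ preserve a lattice in the $\Q$-vector space $V$. Let $L$ be a connected semisimple $\Q$-group whose almost $\Q$-simple factors all have $\Q$-rank at least $2$. Let $H_1$ and $H_2$ be full groups that contain $L$ and are normally generated by $L$. Then the algebraic group $H$ generated by $H_1$ and $H_2$ is full and is normally generated by $L$.
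\end{lemma}

\begin{proof}
The second assertion is clear, and it implies that $H$ is perfect. Let $S$ be a maximal $\Q$-split torus of $L$. All weights below are weights of $S$. By a \emph{generator} we mean a vector of nonzero weight in $\mf h_1$ or $\mf h_2$. Generators are nilpotent, hence good. Those in $\mf h_i$ generate an ideal of $\mf h_i$ that contains $\mf l$, so the generators generate $\mf h$.

We start with two observations. First, the good vectors of a given nonzero weight form a subspace, and the bracket of two good vectors is good if their weights are nonzero and not negative multiples of each other. Both facts follow from (A1), applied to the vectors of $\End(V)$ with weights in an open half space.

Second, a generator $x\in\mf h_i$ of weight $\mu$ is a sum of brackets $[r,x']$, where $r\in\mf l$ and $x'\in\mf h_i$ are generators with weights off the line $\Q\mu$. Indeed, the root vectors of $\mf l$ with weights off this line generate an ideal of $\mf l$. By the rank assumption that ideal meets every simple factor, so it is $\mf l$. A functional on the weight space $(\mf h_i)_\mu$ that kills all the brackets $[r,x']$ is therefore $\mf l$-invariant. Since $\mu\ne0$, it is zero.

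\emph{Step 1: every vector of nonzero weight in $\mf h$ is good.} Let $\mf p\subset\mf h$ be spanned by the good vectors of nonzero weight, together with the brackets $[x,y]$ in which $x$ is a generator and $y$ is a good vector of the opposite weight. It is enough to show that $\mf p$ is stable under brackets with generators, since then $\mf p=\mf h$.

Let $x$ be a generator of weight $\mu$, and let $y$ be good of weight $\nu\neq 0,-\mu$. If $\nu$ is not a negative multiple of $\mu$, then $[x,y]$ is good. Otherwise write $x$ as a sum of terms $[r,x']$, and use
\[
[[r,x'],y]=[r,[x',y]]-[x',[r,y]].
\]
Each bracket on the right pairs two vectors with linearly independent weights, because $\mu+\nu\ne0$. So $[x,y]$ is good.

Next let $z=[x,y]$ have weight zero, with $x$ of weight $\mu$, and let $x''$ be a generator. If the weight of $x''$ is off $\Q\mu$, then
\[
[x'',z]=[[x'',x],y]+[x,[x'',y]]
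\]
is good, for the same reason. Otherwise write $x''$ as a sum of terms $[r,x']$. We have just shown that $[x',z]$ and $[r,z]$ are good. Hence $[r,[x',z]]-[x',[r,z]]$ is good. This completes Step 1.

\emph{Step 2: the group $H$ is full.} Write $H=F\ltimes N$, with $N$ unipotent and with $F$ semisimple and containing $L$. The group $L$ projects nontrivially to each almost $\Q$-simple factor of $F$. So each factor has $\Q$-rank at least $2$, and some cocharacter of $S$ acts nontrivially on it. The positive and negative weight spaces of this cocharacter define the unipotent radicals of two opposite parabolic subgroups of the factor. They are full by Step 1, so $F$ is full by (A2).

The good elements of $\mf n$ form a subalgebra. It is normalized by $\Gamma\cap F$, and hence by $F$, by Borel's density theorem. Every nontrivial irreducible $F$-module has a nonzero $S$-weight, since $L$ normally generates $F$. So this subalgebra contains $[\mf f,\mf n]$, which generates $\mf n$ because $H$ is perfect. Thus $N$ is full, and so is $H$.
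\end{proof}

For $n\ge2\ell-1$, let $\mathbf H_n$ be the algebraic group of unitary elements of $A_n$ that act trivially on the inner modules and have determinant one on every simple module. It is an extension of $\prod_{\lambda\ \mathrm{outer}}SU(D_{n,\lambda})$ by $\exp\mf r$. It is normalized by $B_n$, and it is full by Theorem \ref{whole}. It is perfect, because every summand of \eqref{layer} involves an outer label.

\begin{lemma}\label{levi}
Let $n\ge2\ell+2$, and let $\mathbf L$ be a Levi subgroup of $\mathbf H_{n-1}$. Then every almost $\Q$-simple factor of $\mathbf L$ has $\Q$-rank at least $2$, and $\mathbf L$ is contained in $\mathbf H_n$ and normally generates it.
\end{lemma}

\begin{proof}
The $\Q$-rank of $SU(D_{m,\lambda})$ is the largest dimension of a totally isotropic subspace. Let $m\ge2\ell+1$, and let $\lambda$ be outer for $m$. By Lemma \ref{branch}(a), we may lower $m$ and $\lambda$ together, passing to an orthogonal summand each time, until $\lambda$ is critical. Then we apply Lemma \ref{branch}(b). If $m-\lambda\ge4$, the totally isotropic subspace $E$ is an outer module, so its dimension is at least $3$. If $m-\lambda=2$, the critical label that we reach is at least $2\ell-1$. So $M_1$ is outer and contains a nonzero isotropic vector, which together with $E$ spans a totally isotropic plane. This proves the first assertion.

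Inner modules restrict to direct sums of inner modules, and $\mathbf L$ is perfect. So $\mathbf L\subset\mathbf H_n$. Each outer $A_n$-module has an outer composition factor over $A_{n-1}$, as we saw in the proof of Lemma \ref{sep}. So $\mathbf L$ projects nontrivially to each factor $SU(D_{n,\lambda})$. The quotient of $\mathbf H_n$ by the normal closure of $\mathbf L$ is then both unipotent and perfect, hence trivial.
\end{proof}

\section{Proof of Theorem \ref{surf}}

\begin{proof}
Let $K'$ be the field over which $V$ is given, and regard $V$ as a $\Q$-vector space. Let $G\subset GL(V)$ be the image of the extended mapping class group, and let $\Gamma\subset G$ be the normal subgroup generated by the $\sigma_i$. Fullness will refer to $\Gamma$. Let $L\subset H$ be the images of $\mathbf L\subset\mathbf H_n$ in $GL(V)$. The group $H$ is full, and it is nontrivial because $V$ has an outer composition factor.

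By the Birman exact sequence \cite{Bir}, $\M(\Sigma,n)$ is generated by the half twists, by classes supported outside the disc, and by classes that push the last marked point along loops missing a smaller disc around the other points. The generators of the last two kinds commute with $\sigma_1,\dots,\sigma_{n-2}$. Their lifts to $G$ commute with these operators up to scalars. The scalars are $1$, because multiplication by any other scalar changes the spectrum $\{1,-t\}$. So $G$ is generated by the image of $B_n$ and by elements that centralize $A_{n-1}$, and hence $L$.

By Lemmas \ref{amalg} and \ref{levi}, there is a largest full group $F$ that contains $L$ and is normally generated by $L$. It contains $H$. We claim that $G$ normalizes $F$. Conjugation by $G$ preserves fullness, so this is clear for the elements that centralize $L$. If $g$ is a braid, then $gFg^{-1}$ contains $H$ and is normally generated by $gLg^{-1}\subset H$. Since $L$ normally generates $H$, it also normally generates $gFg^{-1}$. So $gFg^{-1}=F$, as claimed.

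The group $\Gamma\cap F$ is arithmetic in $F$, and it remains to show that it has finite index in $\Gamma$. Since $V$ is irreducible and $G$ normalizes $F$, the perfect group $F$ is semisimple and has no nonzero invariants in $V$. It commutes with $K'$, because $\Gamma\cap F$ is Zariski dense in it. For each embedding of $K'$ in $\C$, split $V\otimes_{K'}\C$ into $F$-isotypic components $U=U_1\otimes U_2$, where $U_1$ is a nontrivial irreducible $F$-module.

Let $s$ be a $G$-conjugate of $\sigma_1$. It is diagonalizable, with two eigenvalues that are not opposite. As in Step 1 of Lemma \ref{crit}, it therefore preserves each $U$, and it acts there as $a\otimes b$. We claim that $a$ is not a scalar. Since $G$ permutes the components, it is enough to check this for $s=\sigma_1$. If $a$ were a scalar, the same would hold for every $\sigma_i$. The image of $B_n$ contains a Zariski dense subgroup of the perfect group $H$, so $H$ would act trivially on $U_1$. This is impossible, because $H$ normally generates $F$.

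If $b$ were not a scalar either, then $a\otimes b$ would have two opposite eigenvalues or at least three eigenvalues. So $b$ is a scalar, and $\Gamma$ acts on each $U$ through $GL(U_1)\otimes1$.

Let $\overline\Gamma$ be the Zariski closure of $\Gamma$. A subgroup of finite index in $\overline\Gamma$ acts on $F$ by inner automorphisms. By Schur's lemma, an element of $\overline\Gamma$ that centralizes $F$ is a scalar on each $U$. Its determinant on $U$ lies in the finite group generated by a conjugate of $-t$, so there are only finitely many such elements. Hence $F$ is the identity component of $\overline\Gamma$, and $\Gamma$ is arithmetic.

Finally, suppose that $\Gamma$ is absolutely irreducible. Then each $V\otimes_{K'}\C$ is a single component with $\dim U_2=1$, so the centralizer of $F$ in $G$ consists of scalars. It follows that a subgroup of finite index in the projective image of $G$ lies in the projective image of $F$. That subgroup preserves a lattice in $\End_{K'}(V)$, and it contains a subgroup of finite index in the image of $\Gamma$. So it is arithmetic.
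\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} N. A'Campo, Tresses, monodromie et le groupe symplectique, \emph{Comment. Math. Helv.} 54 (1979).

\bibitem{ABCPT} J. Asher, J. Berean-Dutcher, C. Cordova, J. Parra-Martinez and R. Tuddenham, Property F implies weak integrality for non-degenerate pivotal braided fusion categories, arXiv:2611.12836.

\bibitem{BM} Y. Benoist and S. Miquel, Arithmeticity of discrete subgroups containing horospherical lattices, \emph{Duke Math. J.} 169 (2020).

\bibitem{Bir} J. Birman, \emph{Braids, Links, and Mapping Class Groups}, Ann. of Math. Studies 82, Princeton, 1974.

\bibitem{DM} P. Deligne and G. D. Mostow, Monodromy of hypergeometric functions and non-lattice integral monodromy, \emph{Publ. Math. IH\'ES} 63 (1986).

\bibitem{DE} B. Deroin and B. Eynard, Toledo invariants of topological quantum field theories, preprint, 2022.

\bibitem{DGS} R. Detcherry, P. Godfard and R. Santharoubane, On the density and surjectivity of $SO(3)$-Witten--Reshetikhin--Turaev quantum representations, arXiv:2607.09633.

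\bibitem{EJK} M. Ershov, A. Jaikin-Zapirain and M. Kassabov, Property (T) for groups graded by root systems, \emph{Mem. Amer. Math. Soc.} 249 (2017).

\bibitem{FLW} M. Freedman, M. Larsen and Z. Wang, The two-eigenvalue problem and density of Jones representation of braid groups, \emph{Comm. Math. Phys.} 228 (2002).

\bibitem{Fun} L. Funar, On the TQFT representations of the mapping class groups, \emph{Pacific J. Math.} 188 (1999).

\bibitem{GW} F. Goodman and H. Wenzl, The Temperley--Lieb algebra at roots of unity, \emph{Pacific J. Math.} 161 (1993).

\bibitem{Jones86} V. F. R. Jones, Braid groups, Hecke algebras and type II$_1$ factors, in \emph{Geometric Methods in Operator Algebras}, Pitman Res. Notes Math. 123, 1986.

\bibitem{Jones} V. F. R. Jones, Hecke algebra representations of braid groups and link polynomials, \emph{Ann. of Math.} 126 (1987).

\bibitem{Katz} N. Katz, \emph{Exponential Sums and Differential Equations}, Ann. of Math. Studies 124, Princeton, 1990.

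\bibitem{KS} T. Koberda and R. Santharoubane, Irreducibility of quantum representations of mapping class groups with boundary, arXiv:1701.08901.

\bibitem{Ku} G. Kuperberg, Denseness and Zariski denseness of Jones braid representations, \emph{Geom. Topol.} 15 (2011).

\bibitem{KM} G. Kuperberg and S. Ming, On TQFT representations of mapping class groups with boundary, arXiv:1809.06896.

\bibitem{LW} M. Larsen and Z. Wang, Density of the $SO(3)$ TQFT representation of mapping class groups, \emph{Comm. Math. Phys.} 260 (2005).

\bibitem{LR}ature E. Li and Y. Ruan, Property F and weak integrality of braided fusion categories, arXiv:2611.06505.

\bibitem{Mar} G. A. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem{McM} C. McMullen, Braid groups and Hodge theory, \emph{Math. Ann.} 355 (2013).

\bibitem{MN} G. Menet and D.-M. Nguyen, Representations of braid groups via cyclic covers of the sphere: Zariski closure and arithmeticity, preprint, 2023.

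\bibitem{RagB} M. S. Raghunathan, \emph{Discrete Subgroups of Lie Groups}, Springer, 1972.

\bibitem{Rag} M. S. Raghunathan, A note on generators for arithmetic subgroups of algebraic groups, \emph{Pacific J. Math.} 152 (1992).

\bibitem{RSA} D. Ridout and Y. Saint-Aubin, Standard modules, induction and the structure of the Temperley--Lieb algebra, \emph{Adv. Theor. Math. Phys.} 18 (2014).

\bibitem{Rob} J. Roberts, Irreducibility of some quantum representations of mapping class groups, arXiv:math/9909128.

\bibitem{SV} R. Sharma and T. N. Venkataramana, Generators for arithmetic groups, \emph{Geom. Dedicata} 114 (2005).

\bibitem{Tits} J. Tits, Syst\`emes g\'en\'erateurs de groupes de congruence, \emph{C. R. Acad. Sci. Paris} 283 (1976).

\bibitem{Vas} L. N. Vaserstein, On the group $SL_2$ over Dedekind rings of arithmetic type, \emph{Mat. Sb.} 89 (1972).

\bibitem{Ven94} T. N. Venkataramana, On systems of generators of arithmetic subgroups of higher rank groups, \emph{Pacific J. Math.} 166 (1994).

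\bibitem{Ven14} T. N. Venkataramana, Image of the Burau representation at $d$-th roots of unity, \emph{Ann. of Math.} 179 (2014).

\end{thebibliography}

\end{document}
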